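# Optimal rates for spectral pinching in positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ be closed with $\mathrm{Ric}\ge (n-1)g$. Bertrand proved that $\lambda_k$ is close to $n$ exactly when $M$ contains $k$ almost orthogonal pairs of almost antipodal points, or equivalently an approximate copy of $\mathbb S^{k-1}$. We determine the optimal exponents in the first equivalence, in both directions and for every $k$. We also prove that $\lambda_n-n$, $\lambda_{n+1}-n$, the volume deficit, the radius deficit and $d_{GH}(M,\mathbb S^n)$ are comparable when small. Thus the sphere theorems of Colding, Petersen and Aubry hold with a linear rate.

## Introduction

For $n\ge2$, let $\mathcal M_n$ be the class of closed connected Riemannian $n$-manifolds with $\mathrm{Ric}\ge(n-1)g$. The nonzero eigenvalues of such a manifold satisfy $n\le\lambda_1\le\lambda_2\le\cdots$. Write $\operatorname{rad}M=\min_x\max_y d(x,y)$. The unit sphere is stable in this class in the following sense.

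**Theorem 0.1** ([C1, C2, P, A]). *If one of the quantities*
$$\operatorname{vol}\mathbb S^n-\operatorname{vol}M,\quad \pi-\operatorname{rad}M,\quad d_{GH}(M,\mathbb S^n),\quad \lambda_{n+1}-n,\quad\lambda_n-n$$
*tends to $0$ along a sequence in $\mathcal M_n$, then so do the others.*

Bertrand described what happens when fewer eigenvalues are pinched.

**Definition 0.2.** The manifold $M$ has property $P_k(\eta)$ if there are points $x_1,y_1,\dots,x_k,y_k$ with $d(x_i,y_i)>\pi-\eta$ for all $i$ and $|d(x_i,x_j)-\pi/2|<\eta$ for $i\ne j$. For $1\le k\le n+1$, set
$$\varepsilon_k=\min(1,\lambda_k-n),\qquad \eta_k=\inf\{\eta:P_k(\eta)\text{ holds}\},\qquad \gamma_k=\inf_{A\subset M}d_{GH}(A,\mathbb S^{k-1}).$$
Subsets carry the restricted distance and spheres carry the angular distance. Note that $\eta_k\le2\gamma_k$.

**Theorem 0.3** ([B]). *If one of $\varepsilon_k,\eta_k,\gamma_k$ tends to $0$ along a sequence in $\mathcal M_n$, then so do the other two.*

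Honda [H] later identified the limit spaces as iterated spherical suspensions. Rates are known at the two ends of the range.

For $k=1$ one has
$$\pi-\operatorname{diam}M\le C(n)\,\varepsilon_1^{1/n};\tag{0}$$
see [BBG] and, in this form, [CMS]. For $k\ge n$, Aubry [A] proved $d_{GH}(M,\mathbb S^n)\le C(n)\varepsilon_n^{\beta(n)}$ for some $\beta(n)>0$. In terms of $\varepsilon_{n+1}$, his exponents are $1/(384(n+1)^3)$ for the distance and $1/(2n+2)$ for the volume. His Gromov–Hausdorff estimate is still the one used in recent work [KP], and I know of no better one. Wang and Zhao [WZ] showed that the associated eigenmap is a bi-Hölder diffeomorphism which need not be uniformly bi-Lipschitz. Linear estimates are known for the distribution of a single eigenfunction [FGS].

We prove the following three results. In each, $M\in\mathcal M_n$ and $C$ depends only on $n$.

**Theorem 0.4.** *Let $1\le k\le n+1$ and $m=\max(1,n+1-k)$. Then*
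$$C^{-1}\varepsilon_k\le\eta_k\le C\,\varepsilon_k^{1/m}.$$
*Both exponents are optimal for every $n$ and $k$, even among manifolds of sectional curvature at least $1$.*

**Theorem 0.5.** *Each of the quantities*
$$\varepsilon_n,\quad\varepsilon_{n+1},\quad \operatorname{vol}\mathbb S^n-\operatorname{vol}M,\quad\pi-\operatorname{rad}M,\quad d_{GH}(M,\mathbb S^n),\quad\gamma_n,\quad\gamma_{n+1}$$
*is at most $C$ times any other. In particular,*
$$d_{GH}(M,\mathbb S^n)\le C(\lambda_n-n)\qquad\text{and}\qquad d_{GH}(M,\mathbb S^n)\le C(\operatorname{vol}\mathbb S^n-\operatorname{vol}M).$$

**Theorem 0.6.** *Let $2\le k\le n-1$ and $m=n+1-k$.*

1. *Every set of $N$ points of $\mathbb S^{k-1}$ admits a map to $M$ that changes distances by at most $C(N^2\varepsilon_k)^{1/m}$.*
2. *If $n\ge4$, then $\gamma_k\le C\varepsilon_k^{1/(n-1)}$. If $n=3$, then $\gamma_2\le C(\varepsilon_2\log(2/\varepsilon_2))^{1/2}$.*

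The power of $\varepsilon_k$ in (1) is optimal for every $k$, and the power in (2) is optimal for $k=2$. Two points remain open. For $3\le k\le n-1$, I only show that the best exponent for $\gamma_k$ lies between $1/(n-1)$ and $1/(n+1-k)$. I also do not remove the logarithm when $(n,k)=(3,2)$.

As in [P, A, B], we study the map $F$ formed by the first $k$ eigenfunctions and the Gram matrix of the pairs $(\nabla f,f)$. We use the fact that the defect of this matrix is almost superharmonic. For $k<n$, we follow an almost volume-preserving rotation field from a random starting point. Averaging along curves in this way goes back to [CC, CN, KW]. For $k\ge n$, the main new tool is an inequality for the volumes of the fibres of projections of $F$ (Proposition 4.1). Its proof uses integrations by parts of the kind found in [FGS]. Its error term is controlled by an induction on scales, in the spirit of [CJN].

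Section 1 contains the estimates on eigenfunctions. Section 2 bounds eigenvalues from above and gives the examples. Section 3 treats finite configurations, and Section 4 the Gromov–Hausdorff distance.

## 1. Preliminary results

The letters $C,c$ denote positive constants depending only on $n$. The same convention applies to $O(\cdot)$ and to the word "small". All the quantities above are bounded by $C$, so in each estimate we may assume that the controlling quantity is small. By Obata's theorem we may also assume $\lambda_1>n$.

We write $\nu$ for the volume measure normalized to mass $1$, $\Delta=\operatorname{div}\nabla$, and $A:B=\operatorname{tr}(A^TB)$.

### 1.1. Volume comparison and the heat kernel

Let $\omega(t)$ be the normalized volume of a ball of radius $t$ in $\mathbb S^n$. By Bishop–Gromov, $\nu(B(x,t))\ge\omega(t)\ge ct^n$ for $t\le\pi$. Since $\omega(\pi-t)=1-\omega(t)$, disjointness of balls gives
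$$\nu(B(x,t))\le\omega(t+s)\quad\text{if some point lies at distance at least }\pi-s\text{ from }x.\tag{1}$$

**Lemma 1.1.** *If $d(x,z)\ge\pi-s$ and $d(y,z)\ge\pi-s$, then $d(x,y)\le Cs$.*

*Proof.* Assume $s<\pi/2$ and put $t=d(x,y)/2$. The balls $B(x,t)$, $B(y,t)$ and $B(z,\pi-s-t)$ are disjoint. Hence $2\omega(t)\le\omega(t+s)\le(1+s/t)^n\omega(t)$. ∎

Let $T_t=e^{t\Delta}$, with kernel $h_t$ relative to $\nu$. The Li–Yau estimates [LY] and the gradient estimate for the heat kernel [Ko] give
$$h_t(x,y)\le Ct^{-n/2}e^{-d(x,y)^2/5t}\qquad(0<t\le4),\tag{2}$$
$$T_tu(y)+\sqrt t\,|\nabla T_tu|(y)\le C\,T_{4t}u(x)\qquad(u\ge0,\ d(x,y)\le\sqrt t).\tag{3}$$
In particular, $\|T_1u\|_{C^1}\le C\|u\|_{L^1}$ and $\|\nabla T_tu\|_\infty\le Ct^{-1/2}\|u\|_\infty$.

By (2) and $\lambda_1\ge n$, the Green function $\int_0^\infty(h_t-1)\,dt$ is at least $-C$. Therefore, for a constant $a\ge0$,
$$\Delta u\ge-a\quad\Longrightarrow\quad u\le\textstyle\int u\,d\nu+Ca.\tag{4}$$

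### 1.2. The Gram matrix of the eigenfunctions

Fix $k$ and suppose that $\varepsilon=\lambda_k-n$ is small. Take orthogonal eigenfunctions $\phi_1,\dots,\phi_k$ for $\lambda_1,\dots,\lambda_k$ with $\int\phi_i^2d\nu=1/(n+1)$. Put
$$F=(1-C_0\varepsilon)(\phi_1,\dots,\phi_k),\qquad f_v=v\cdot F,\qquad H_v=\nabla^2f_v+f_vg\qquad(v\in\mathbb R^k).$$
Define two functions on $M$ with values in symmetric $k\times k$ matrices by
$$Q=I-FF^T-dF\,dF^T,\qquad \mu(v,w)=\langle H_v,H_w\rangle+(\mathrm{Ric}-(n-1)g)(\nabla f_v,\nabla f_w).$$
Then $\mu\ge0$. Write $\Lambda=\operatorname{tr}\mu$.

**Lemma 1.2.** *For a suitable $C_0=C_0(n)$,*
$$Q\ge0,\qquad\Delta F=-nF+O(\varepsilon),\qquad\Delta Q=-2\mu+O(\varepsilon),\qquad\textstyle\int(|Q|+\Lambda)\,d\nu\le C\varepsilon.\tag{5}$$

*Proof.* Since $\phi_i=e^{\lambda_i}T_1\phi_i$, the map $F$ is bounded in $C^1$. For a unit vector $v$, Bochner's formula gives
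$$\tfrac12\Delta(f_v^2+|\nabla f_v|^2)=\mu(v,v)+O(\varepsilon).$$
If $C_0=0$, the mean of $f_v^2+|\nabla f_v|^2$ lies in $[1,1+\varepsilon]$. By (4), this function is then at most $1+C\varepsilon$. A large enough $C_0$ therefore makes $Q\ge0$, with $\int\operatorname{tr}Q\,d\nu\le C\varepsilon$. Integrating the Bochner formula bounds $\int\Lambda\,d\nu$. ∎

It follows that $|F|\le1$, that $F$ is $1$-Lipschitz, and that $|\nabla f_\theta|^2\le1-f_\theta^2$ for unit vectors $\theta$. Duhamel's formula $Q=T_1Q-\int_0^1T_t\Delta Q\,dt$ gives
$$Q=2\int_0^1T_t\mu\,dt+E,\qquad\|E\|_{C^1}\le C\varepsilon.\tag{6}$$

For $\alpha\in\{0,\frac12,1\}$, set
$$I_\alpha=\varepsilon+\int_0^4t^{-\alpha/2}\,T_t\Lambda\,dt.$$
For each unit vector $\theta$, choose a maximum point $p_\theta$ of $f_\theta$, measurably in $\theta$.

**Lemma 1.3.** *For unit $\theta$ and $x,y\in M$:*

(a) $|Q|\le CI_0$ *and* $|Q|+|\nabla Q|\le CI_1$;

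(b) $Q(\theta,\theta)(x)-Q(\theta,\theta)(y)\le C\,d(x,y)^{1/2}I_{1/2}(x)$;

(c) $|\nabla f_\theta|(x)\le C\,d(x,p_\theta)$.

*Proof.* Part (a) follows from (3) and (6).

For (b), let $u=\mu(\theta,\theta)$. By (3),
$$T_tu(x)-T_tu(y)\le C\min\big(1,\,d(x,y)/\sqrt t\big)\,T_{4t}u(x).$$
Bound the minimum by $(d(x,y)/\sqrt t)^{1/2}$ and use (6).

For (c), let $u=\max f_\theta-f_\theta$. Since $|\Delta u|\le C$, Duhamel's formula and (3) give
$$|\nabla u|\le Ct^{-1/2}T_{4t}u+C\sqrt t\le C(u/\sqrt t+\sqrt t).$$
Taking $t=u(x)$ shows $|\nabla u|\le C\sqrt u$. Thus $\sqrt u$ is $C$-Lipschitz, and (c) follows. ∎

## 2. Manifolds with property $P_k(\eta)$

This section proves the lower bound in Theorem 0.4 and the optimality statements.

**Theorem 2.1.** *We have $\varepsilon_k\le C\eta_k$. Moreover, $\varepsilon_{n+1}\le C(\pi-\operatorname{rad}M)$ and $\varepsilon_{n+1}\le C(\operatorname{vol}\mathbb S^n-\operatorname{vol}M)$.*

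### 2.1. Proof of Theorem 2.1

We use the test functions of [P, B]. Let $\delta$ be small, and suppose that $x_1,\dots,x_k$ satisfy
$$|d(x_i,x_j)-\tfrac\pi2|\le\tfrac1{2k}\quad(i\ne j),\qquad\nu(B(x_i,t))\le\omega(t)+\delta\quad(0\le t\le\pi).\tag{7}$$
We claim that $\lambda_k\le n+C\delta$.

The distribution function of $d(x_i,\cdot)$ is within $\delta$ of $\omega$. Hence $u_i=\cos d(x_i,\cdot)$ has mean $\bar u_i=O(\delta)$, and $\int(|\nabla u_i|^2-nu_i^2)\,d\nu=O(\delta)$. The form $\mathcal B(u)=\int(|\nabla u|^2-nu^2)\,d\nu$ is nonnegative on functions of mean zero. By Cauchy–Schwarz,
$$\mathcal B\Big(\sum b_i(u_i-\bar u_i)\Big)\le C\delta\qquad\text{whenever }|b|=1.$$

Choose $j$ with $|b_j|\ge k^{-1/2}$. Then $|\sum b_iu_i(x_j)|\ge\frac12k^{-1/2}$. Since $\sum b_iu_i$ is $C$-Lipschitz, Bishop–Gromov gives $\|\sum b_i(u_i-\bar u_i)\|_2\ge c$. The min–max principle proves the claim.

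If $P_k(\eta)$ holds with $\eta$ small, then (1) gives (7) with $\delta=C\eta$. If the radius deficit or the volume deficit is small, Theorem 0.1 provides $n+1$ points satisfying the first condition in (7). The second condition holds with $\delta$ equal to $C$ times the deficit, by (1) or by Bishop's inequality respectively. ∎

### 2.2. Examples

On the sphere of radius $1-t$ we have $\eta_k\le\pi t$ and $\varepsilon_k\ge ct$. So the exponent in the lower bound of Theorem 0.4 is optimal. For $k\ge n$, these spheres also show that the upper exponent is optimal. The next proposition covers the remaining cases, including Theorem 0.6.

**Proposition 2.2.** *Let $1\le k\le n-1$ and $m=n+1-k$. For small $r>0$ there is a closed $n$-manifold $M_r$ of sectional curvature at least $1$ such that*
$$\lambda_k\le n+Cr^m\qquad\text{and}\qquad\pi-\operatorname{diam}M_r\ge cr.$$

*Proof.* Fix a smooth even convex function $\psi$ with $\psi(t)=|t|$ for $|t|\ge1$. On $\mathbb R^k\times\mathbb R^m$ put
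$$\varphi_r(x,y)=r|x|\,\psi\big(|y|/(r|x|)\big),\qquad\varphi_r(0,y)=|y|.$$
The function $(a,b)\mapsto a\psi(b/a)$ is convex and nondecreasing in each of $a,b\ge0$. Hence $\varphi_r$ is convex. It is also $1$-homogeneous, uniformly Lipschitz, and smooth away from the origin.

Let $M_r$ be the intersection of its graph with $\mathbb S^{n+1}$. This is a smooth convex hypersurface of $\mathbb S^{n+1}$, so its sectional curvature is at least $1$. Its second fundamental form is bounded by $C/r$.

Let $M_0$ be defined in the same way by the function $|y|$. Its metric is
$$dt^2+\cos^2t\,g_{\mathbb S^{k-1}}+\tfrac12\sin^2t\,g_{\mathbb S^{m-1}}.$$
Its volume is $2^{-(m-1)/2}\operatorname{vol}\mathbb S^n$, and the nonzero linear functions of $x$ have Rayleigh quotient $n$ on it. The hypersurfaces $M_r$ and $M_0$ coincide outside sets of volume $O(r^m)$. Linear functions of $x$ have mean zero on $M_r$ by symmetry, so $\lambda_k(M_r)\le n+Cr^m$.

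Take $t=cr$ with $c$ small. By the bound on the second fundamental form, every ball of radius $t$ in $M_r$ has at least $0.9$ times the volume of such a ball in $\mathbb S^n$. Since $m\ge2$, its normalized volume is at least $1.2\,\omega(t)$ for small $r$. With $s=\pi-\operatorname{diam}M_r$, inequality (1) gives $1.2\le(1+s/t)^n$. ∎

## 3. Eigenvalues close to $n$

Here $2\le k\le n-1$ and $m=n+1-k\ge2$. We prove Theorem 0.6(1). Applied to $\{\pm e_1,\dots,\pm e_k\}$, it gives the upper bound of Theorem 0.4 in this range.

The arguments use only (5) and its consequences. They therefore also apply to the orthogonal projection of $F$ onto a subspace, with $k$ replaced by the dimension of that subspace.

### 3.1. Poles

Call $x$ an *$s$-pole for $\theta\in\mathbb S^{k-1}$* if $d(x,\{f_\theta\le0\})\ge\pi/2-s$.

**Lemma 3.1.** *Let $\Sigma=-\Sigma\subset\mathbb S^{k-1}$. Suppose that for all $\theta,\theta'\in\Sigma$ there are $s$-poles $x$ for $\theta$ and $x'$ for $\theta'$ with $d(x,x')\le d(\theta,\theta')$. Then some map $\Sigma\to M$ changes distances by at most $Cs$.*

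*Proof.* Assume $s<\pi/2$. A path from a pole for $\theta$ to a pole for $-\theta$ meets $\{f_\theta=0\}$, so it has length at least $\pi-2s$. By Lemma 1.1, any two $s$-poles for the same $\theta\in\Sigma$ are therefore within distance $Cs$.

Choose one pole $x_\theta$ for each $\theta\in\Sigma$. Then $d(x_\theta,x_{\theta'})\le d(\theta,\theta')+Cs$. Conversely,
$$d(x_\theta,x_{\theta'})\ge d(x_\theta,x_{-\theta})-d(x_{\theta'},x_{-\theta})\ge d(\theta,\theta')-Cs.\qquad∎$$

**Lemma 3.2.** *Let $s>0$ be small. The point $x$ is a $Cs$-pole for $\theta$ in each of the following cases:*

(a) $1-f_\theta(x)\le s^2$;

(b) $f_\theta(x)\ge\frac12$, $|\nabla f_\theta|(x)\le s$ *and* $I_{1/2}(x)\le s^{3/2}$.

*Proof.* Part (a) holds because $\arccos f_\theta$ is $1$-Lipschitz.

For (b), let $A=f_\theta(x)$, and let $\phi(t)$ be the value of $f_\theta$ along a unit-speed geodesic from $x$. Since $f_\theta^2+|\nabla f_\theta|^2=1-Q(\theta,\theta)$, Lemma 1.3(b) gives
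$$\phi^2+\phi'^2\le A^2+C_1s^{3/2}(s+t)^{1/2}.\tag{8}$$
Consider
$$\sigma(t)=s+t+K\int_0^ts^{3/2}(s+\tau)^{-3/2}d\tau\ \le\ t+(1+2K)s.$$
Initially $\phi>A\cos\sigma$. Suppose that equality first occurs at a time when $\sigma\le\pi/2$. At that time $\phi'\le-A\sigma'\sin\sigma$, so
$$\phi^2+\phi'^2\ge A^2+A^2(\sigma'^2-1)\sin^2\sigma\ge A^2+\tfrac{2K}{\pi^2}\,s^{3/2}(s+t)^{1/2}.$$
For $K=\pi^2C_1$ this contradicts (8). Hence $\phi>0$ for $t<\pi/2-(1+2K)s$. ∎

### 3.2. Averaging near the sphere $\mathbb S^{k-1}$

**Lemma 3.3.** *Let $0<s\le1$ and let $\theta$ be uniformly distributed on $\mathbb S^{k-1}$. Let $x$ be a random point of $M$ whose conditional law given $\theta$ is at most $Cs^{-n}\nu$. Let $\mathcal A$ be an event on which $|F(x)-\theta|\le Cs$. Then*
$$\mathbb E[1_{\mathcal A}\Lambda(x)]\le C\varepsilon s^{-m},\qquad\mathbb E[1_{\mathcal A}I_\alpha(x)]\le C\varepsilon s^{2-\alpha-m}.$$
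*When $(\alpha,m)=(0,2)$, the second bound has an additional factor $\log(2/s)$.*

*Proof.* Let $\rho$ be the law of $x$ restricted to $\mathcal A$. For a given $x$, the admissible $\theta$ have measure at most $Cs^{k-1}$. Thus $\rho\le Cs^{k-1-n}\nu=Cs^{-m}\nu$.

If $R\ge s$, $x\in B(y,R)$ and $\mathcal A$ occurs, then $|\theta-F(y)|\le CR$. Thus $\rho(B(y,R))\le CR^{k-1}$.

Use the first bound when $t\le s^2$. When $s^2\le t\le4$, use the second bound with (2), summing over dyadic annuli. This gives
$$\int h_t(x,y)\,d\rho(x)\le C\max(s,\sqrt t)^{-m}.$$
Now integrate against $\Lambda(y)\,d\nu(y)$, and then against $t^{-\alpha/2}dt$. ∎

**Lemma 3.4.** *There is $C_2=C_2(n)$ such that, for uniform $\theta$ and $0<r\le1$,*
$$\mathbb P\big(|F(p_\theta)-\theta|>C_2r\big)\le C\varepsilon r^{-m}.$$

*Proof.* Let $s\le\frac12$ and $x\in B(p_\theta,s)$. We have $dF(\nabla f_\theta)=\theta-f_\theta F-Q\theta$. By Lemma 1.3(c), $|\theta-f_\theta F|\le Cs+|Q|$ at $x$.

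Also $f_\theta(x)\ge-\frac12$, so
$$1-f_\theta\le2(1-f_\theta^2)=2\,\theta\cdot(\theta-f_\theta F)$$
at $x$. It follows that $|\theta-F|\le3|\theta-f_\theta F|$ there. Consequently, for some $C_1\ge4$,
$$|F(p_\theta)-\theta|\le C_1\big(s+|Q|(x)\big)\qquad(x\in B(p_\theta,s)).$$
This also holds trivially for $s>\frac12$.

Let $\mathcal A_s$ be the event $2C_1s<|F(p_\theta)-\theta|\le4C_1s$, which is empty for $s\ge1$. On $\mathcal A_s$ we have $|Q|\ge s$ throughout $B(p_\theta,s)$. Choose $x$ uniformly in this ball. Lemmas 1.3(a) and 3.3 give $s\,\mathbb P(\mathcal A_s)\le C\varepsilon s^{1-m}$. Sum over $s=2^ir$, $i\ge0$, and take $C_2=2C_1$. ∎

### 3.3. Proof of Theorem 0.6(1)

Let $(\theta,\theta')$ be a uniformly distributed orthonormal pair, and put $\theta_t=\cos t\,\theta+\sin t\,\theta'$.

**Proposition 3.5.** *Let $r$ be small and $\kappa=\varepsilon r^{-m}$. There are a random curve $(x_t)_{0\le t\le3\pi}$ of speed at most $1$ and an event $\mathcal G$ of probability at least $1-C\kappa$ with the following properties.*

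(a) *On $\mathcal G$, $|F(x_t)-\theta_t|+|\nabla f_{\theta_t}|(x_t)\le Cr$ for all $t$.*

(b) *For each $t$, the bounds of Lemma 3.3 hold with $(x,\mathcal A,s)=(x_t,\mathcal G,r)$.*

(c) $|\frac d{dt}f_{\theta_t}(x_t)|\le|Q|(x_t)$.

*Proof.* Choose $x_0$ uniformly in $B(p_\theta,r)$ and follow the flow of
$$X=f_\theta\nabla f_{\theta'}-f_{\theta'}\nabla f_\theta.$$
Let $R$ be the skew-symmetric matrix $Rv=(\theta\cdot v)\theta'-(\theta'\cdot v)\theta$. Then $\dot\theta_t=R\theta_t$ and $X=dF^TRF$. By (5) and the definition of $Q$,
$$|X|\le1,\qquad\operatorname{div}X=O(\varepsilon),\qquad dF(X)=RF-QRF.$$
The last identity gives (c), and also
$$\tfrac d{dt}|F(x_t)-\theta_t|\le|Q|(x_t).\tag{9}$$
The bound on the divergence shows that, given $(\theta,\theta')$, the law of $x_t$ is at most $Cr^{-n}\nu$.

Let $\mathcal A_t$ be the event that $|F(p_\theta)-\theta|\le C_2r$ and that $|F(x_\tau)-\theta_\tau|\le(C_2+2)r$ for all $\tau\le t$. Since $\theta_t$ is uniform, Lemma 3.3 applies to $(\theta_t,x_t,\mathcal A_t)$.

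Let $\mathcal G$ be the event that $\mathcal A_0$ occurs and that
$$\int_0^{3\pi}1_{\mathcal A_t}\big(|Q|+|\nabla Q|\big)(x_t)\,dt<r,\qquad\int_0^{3\pi}1_{\mathcal A_t}\Lambda(x_t)\,dt\le1.$$
Lemmas 1.3(a), 3.3 and 3.4, with Markov's inequality, give $\mathbb P(\mathcal G)\ge1-C\kappa$. On $\mathcal G$ we have $|F(x_0)-\theta|\le(C_2+1)r$. By (9) and continuity, $\mathcal G\subset\mathcal A_{3\pi}$. This proves (b) and the first bound in (a).

It remains to estimate $Y(t)=\nabla f_{\theta_t}(x_t)$ on $\mathcal G$. At a fixed time, write $f,H$ for the objects attached to $\theta_t$, and $\dot f,\dot H$ for those attached to $\dot\theta_t$. Then $X=f\nabla\dot f-\dot f\nabla f$, and
$$\frac{DY}{dt}=(\nabla\dot f-fX)+fH(\nabla\dot f)-\dot fH(Y).$$
The first term is $O(r)$, since $|f-1|+|\dot f|\le Cr$. Differentiating the definition of $Q$ gives
$$H(\nabla\dot f)=-\nabla Q(\theta_t,\dot\theta_t)-\dot H(Y).$$
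Therefore
$$|DY/dt|\le Cr+|\nabla Q|+C\sqrt\Lambda\,|Y|.$$
Lemma 1.3(c) gives $|Y(0)|\le Cr$. Gronwall's inequality and the definition of $\mathcal G$ complete the proof of (a). ∎

Now let $\Sigma\subset\mathbb S^{k-1}$ have $N$ points. At the cost of doubling $N$, assume $\Sigma=-\Sigma$. Put $r=(KN^2\varepsilon)^{1/m}$, with $K=K(n)$ large. We may assume that $r$ is small, since otherwise the theorem is trivial.

For a fixed $t$, Proposition 3.5(b) gives
$$\mathbb P\big(\mathcal G\cap\{I_{1/2}(x_t)>r^{3/2}\}\big)\le C\kappa.$$
Fix $a\in[0,\pi]$. By Proposition 3.5(a) and Lemma 3.2(b), with probability at least $1-C\kappa$ the points $x_0$ and $x_a$ are $Cr$-poles for $\theta_0$ and $\theta_a$. Their distance is at most $a$.

Let $U\in O(k)$ be Haar distributed. If $\sigma,\sigma'\in\Sigma$ are at distance $a$, then $(U\sigma,U\sigma')$ has the same law as $(\theta_0,\theta_a)$. There are $N^2$ pairs, and $CN^2\kappa=C/K<1$. Thus, for some $U$, the set $U\Sigma$ satisfies the hypothesis of Lemma 3.1 with $s=Cr$. ∎

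## 4. Gromov–Hausdorff closeness

We first finish Theorem 0.6 and then prove Theorem 0.5.

### 4.1. Proof of Theorem 0.6(2)

Fix a plane in $\mathbb R^k$ and apply Proposition 3.5 to the projection of $F$ onto it. For this map, $m=n-1$. Take
$$r=(K\varepsilon)^{1/(n-1)}\quad(n\ge4),\qquad r=(K\varepsilon\log(2/\varepsilon))^{1/2}\quad(n=3).$$
Then $\kappa\le1/K$ and $\mathbb E[1_{\mathcal G}|Q|(x_t)]\le Cr^2/K$ for each $t$. For $K$ large, some outcome in $\mathcal G$ therefore satisfies
$$|Q|(x_0)+\int_0^{3\pi}|Q|(x_t)\,dt\le r^2.$$
At $x_0$ we have $f_\theta\ge\frac12$ and $1-f_\theta^2=|\nabla f_\theta|^2+Q(\theta,\theta)\le Cr^2$. Proposition 3.5(c) then gives $1-f_{\theta_t}(x_t)\le Cr^2$ for all $t$.

By Lemma 3.2(a), every $x_t$ is a $Cr$-pole for $\theta_t$. The times $0\le t\le3\pi$ cover every arc of length at most $\pi$ on the great circle, and the plane was arbitrary. So Lemma 3.1 applies with $\Sigma=\mathbb S^{k-1}$ and gives $\gamma_k\le Cr$. ∎

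### 4.2. The volume of the fibres

In this subsection $k$ is arbitrary. Let $V\subset\mathbb R^k$ have dimension $\ell$, with $1\le\ell\le n$. Let $z:M\to V$ be the orthogonal projection of $F$, and let $q,\mu_V$ be the restrictions of the forms $Q,\mu$ to $V$. Thus
$$dz\,dz^T=I-zz^T-q,\qquad\Delta z=-nz+O(\varepsilon).\tag{10}$$
For $\xi\in V$ put $a(\xi)=\mathcal H^{n-\ell}(z^{-1}(\xi))$. Let $a_0(\xi)$ be the same quantity for the orthogonal projection of $\mathbb S^n$ onto an $\ell$-plane identified with $V$.

Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|\xi|\le\frac14$ and to $0$ for $|\xi|\ge\frac12$. For $0<r\le1$ set
$$\varrho=(|\xi|^2+r^2)^{1/2},\qquad u_0=\ell(\ell+2)r^4\varrho^{-\ell-4},\qquad u=\chi u_0.$$
Let $\bar u$ be the mean of $u$ on $\mathbb S^n$. Both $\bar u$ and $\int_Vu$ are at most $C$. In integrals over $M$, functions of $\xi$ are evaluated at $z$.

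**Proposition 4.1.** *We have*
$$\int_V\frac{u\,(a-a_0)}{\sqrt{1-|\xi|^2}}\,d\xi+\bar u\,(\operatorname{vol}\mathbb S^n-\operatorname{vol}M)+r^2\operatorname{vol}M\int\varrho^{-\ell}\operatorname{tr}\mu_V\,d\nu\le C\,\mathcal E(r),$$
*where*
$$\mathcal E(r)=\int\Big[(\varepsilon+|q|)\,\varrho^{1-\ell}+|q|^2\varrho^{-\ell}\Big]d\nu.$$

*Proof.* **Step 1.** Define on $V$
$$\Psi=\varrho^{-\ell}\Big(\frac{r^2}2I+\xi\xi^T\Big),\qquad Z_0=\big(2\varrho^{-\ell}+\ell r^2\varrho^{-\ell-2}\big)\xi.$$
For the Euclidean Laplacian $\Delta_V$ one computes
$$\Delta_V\varrho^{-\ell}=2\ell\varrho^{-\ell-2}-\ell(\ell+2)r^2\varrho^{-\ell-4},$$
$$\Delta_V(\varrho^{-\ell}\xi\xi^T)=2\varrho^{-\ell}I-\big(2\ell\varrho^{-\ell-2}+\ell(\ell+2)r^2\varrho^{-\ell-4}\big)\xi\xi^T.$$
These formulas and differentiation of $Z_0$ give
$$\Delta_V\Psi=\partial Z_0-\tfrac12u_0I,\qquad\operatorname{div}Z_0=u_0.$$
Also $|\partial^i\Psi|\le C\varrho^{2-\ell-i}$ for $i\le2$. By (10),
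$$\Delta(\Psi\circ z)=\Delta_V\Psi+O\big(\varrho^{1-\ell}+|q|\varrho^{-\ell}\big).$$
Pair this with $q$, integrate by parts, and use $\Delta q=-2\mu_V+O(\varepsilon)$. Since $u_0-u$ is bounded, we get
$$\int q:\partial Z_0\,d\nu-\frac12\int u\operatorname{tr}q\,d\nu+2\int\Psi:\mu_V\,d\nu=O(\mathcal E).\tag{11}$$

**Step 2.** For a $C^1$ vector field $Z$ on the closed unit ball of $V$, put
$$\mathcal DZ=(I-\xi\xi^T):\partial Z-n\,\xi\cdot Z.$$
Integrating the divergence of $\sum Z_i(z)\nabla z_i$ and using (10) gives
$$\int\mathcal DZ\,d\nu=\int q:\partial Z\,d\nu+O\Big(\varepsilon\int|Z|\,d\nu\Big).\tag{12}$$
The same computation on $\mathbb S^n$ shows that $\mathcal DZ$ has mean zero there. Hence the smooth radial function
$$w=u-\bar u-\mathcal DZ_0=(\chi-1)u_0-\bar u+\xi\xi^T:\partial Z_0+n\,\xi\cdot Z_0$$
has mean zero on $\mathbb S^n$. It satisfies $|w|\le C\varrho^{1-\ell}$, and its derivatives on $\frac14\le|\xi|\le1$ are bounded independently of $r$.

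On $\mathbb S^n$, the projection has density proportional to $\varsigma(|\xi|)$, where $\varsigma(t)=(1-t^2)^{(n-\ell-1)/2}$. The field $Z_1=\zeta(|\xi|)\,\xi$, with
$$\zeta(t)=\frac1{t^\ell(1-t^2)\varsigma(t)}\int_0^tw(s)\varsigma(s)s^{\ell-1}ds,$$
solves $\mathcal DZ_1=w$. For $t\le\frac12$ the formula gives $|\zeta|+t|\zeta'|\le C\varrho^{1-\ell}$. For $t\ge\frac12$, the mean zero condition lets us replace $\int_0^t$ by $-\int_t^1$. The substitution $s=1-(1-t)\tau$ then shows that $\zeta$ is uniformly $C^1$ up to $t=1$. Thus $|Z_1|+|\partial Z_1|\le C\varrho^{1-\ell}$.

Applying (12) to $Z_0+Z_1$ gives
$$\int u\,d\nu-\bar u=\int q:\partial Z_0\,d\nu+O(\mathcal E).$$
Together with (11), this yields
$$\int u\,(1-\tfrac12\operatorname{tr}q)\,d\nu+2\int\Psi:\mu_V\,d\nu=\bar u+O(\mathcal E).\tag{13}$$

**Step 3.** The Jacobian of $z$ is $J=\det(I-zz^T-q)^{1/2}$. Where $|z|<1$, we have $0\le q\le I-zz^T\le I$, and so
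$$\frac J{\sqrt{1-|z|^2}}\le e^{-\frac12\operatorname{tr}q}\le1-\tfrac12\operatorname{tr}q+\tfrac18(\operatorname{tr}q)^2.$$
Since $u\le C\varrho^{-\ell}$ and $2\Psi\ge r^2\varrho^{-\ell}I$, equation (13) implies
$$\int\frac{uJ}{\sqrt{1-|z|^2}}\,d\nu+r^2\int\varrho^{-\ell}\operatorname{tr}\mu_V\,d\nu\le\bar u+C\mathcal E.$$
Multiply by $\operatorname{vol}M$ and apply the coarea formula. On the sphere, the coarea formula reads
$$\bar u\operatorname{vol}\mathbb S^n=\int_Vu\,a_0\,(1-|\xi|^2)^{-1/2}d\xi.$$
Subtracting proves the proposition. ∎

### 4.3. The eigenmap when $k=n+1$

From now on $k=n+1$ and $\varepsilon=\lambda_{n+1}-n$ is small. We use the following result of Aubry [A, §3]: *under this assumption $M$ is orientable, $F$ does not vanish, and $\Phi=F/|F|:M\to\mathbb S^n$ has degree $\pm1$.*

**Lemma 4.2.**

(a) *We have $1-C\varepsilon\le|F|\le1$, and $\Phi$ is $(1+C\varepsilon)$-Lipschitz.*

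(b) *For all $x,y\in M$, $d(x,y)\le C\big(d(\Phi x,\Phi y)+\varepsilon\big)$.*

(c) *Let $|\xi|\le\frac12$. If $\ell=n$, then $a(\xi)\ge2=a_0(\xi)$. If $\ell=n-1$ and $\xi$ is a regular value of $z$, then $z^{-1}(\xi)$ contains a closed curve along which the $V^\perp$ component of $F$ has nonzero winding number. In particular, $a(\xi)\ge a_0(\xi)-C\varepsilon$.*

*Proof.* The function $w=1-|F|^2\ge0$ has mean $O(\varepsilon)$. By (5),
$$\Delta w=-2(n+1)w+2\operatorname{tr}Q+O(\varepsilon)\ge-2(n+1)w-C\varepsilon.$$
Thus $w\le C(T_1w+\varepsilon)\le C\varepsilon$, which proves (a).

For (b), use surjectivity to choose $x^*$ with $\Phi x^*=-\Phi x$. By (a), both $x$ and $y$ are at distance at least $\pi-d(\Phi x,\Phi y)-C\varepsilon$ from $x^*$. Apply Lemma 1.1.

For (c), the map $(F-\xi)/|F-\xi|$ is homotopic to $\Phi$, so it has odd degree. If $\ell=n$, it takes both unit vectors of $V^\perp$ as values, which gives two points of the fibre.

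If $\ell=n-1$, a generic unit vector of $V^\perp$ is a regular value of this map and has an odd number of preimages. These lie on $z^{-1}(\xi)$, so some component of this fibre has odd winding number. Along it, the $V^\perp$ component of $F$ has norm at least $\sqrt{1-|\xi|^2}-C\varepsilon$. Since $F$ is $1$-Lipschitz and $a_0=2\pi\sqrt{1-|\xi|^2}$, the length bound follows. ∎

**Corollary 4.3.** *Every $M\in\mathcal M_n$ satisfies $\operatorname{vol}\mathbb S^n-\operatorname{vol}M\le C\varepsilon_n$.*

*Proof.* If $\varepsilon_n$ is small, then so is $\varepsilon_{n+1}$, by Theorem 0.1. The map of §1.2 for $k=n$ consists of the first $n$ components of $F$, multiplied by a constant at least $1$. By Lemma 4.2(c), it takes each value of norm at most $\frac12$ at least twice.

Apply Proposition 4.1 to that map, with $\ell=n$ and $r=1$. The first and third terms are nonnegative, $\bar u\ge c$, and $\mathcal E(1)\le C\varepsilon_n$. ∎

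In particular $\operatorname{vol}M\ge c$, and Bishop's inequality gives $\nu(B(x,s))\le Cs^n$. We can now control the error in Proposition 4.1 down to the scale $\varepsilon$.

**Lemma 4.4.** *If $\ell\in\{n-1,n\}$ and $\varepsilon\le r\le1$, then $\mathcal E(r)\le C\varepsilon$.*

*Proof.* For $x\in M$, let $\Lambda_x$ and $q_x$ be the traces of $\mu$ and $Q$ on the fixed subspace $\Phi(x)^\perp$. Define
$$D(r)=\varepsilon+\sup_{x\in M,\ s\ge r}\ s^{2-n}\!\int_{B(x,s)}\Lambda_x\,d\nu,\qquad L(r)=D(r)\log(2+1/r).$$
Both functions are nonincreasing. Moreover, $D(r)\le2^{n-2}D(2r)$, and $D(r)\le C\varepsilon r^{2-n}$ for $r\le1$.

**Step 1.** With $b=1+1/n$, we claim that
$$\int_{B(x,s)}q_x^b\,d\nu\le Cs^nL(s)^b.\tag{14}$$
By (6), $q_x\le C\varepsilon+2\int_0^1T_t\Lambda_x\,dt$. Summing (2) over dyadic annuli gives, on $B(x,s)$ and for $t\le1$,
$$T_t\Lambda_x\le CD(s)/t\quad(t\ge s^2),\qquad T_t(1_{M\setminus B(x,2s)}\Lambda_x)\le CD(s)/s^2\quad(t\le s^2).$$
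These terms contribute at most $CL(s)$ pointwise.

For the remaining term, (2) gives $\|h_t(\cdot,y)\|_b\le Ct^{-n/(2n+2)}$. Hence
$$\int_0^{\min(1,s^2)}\|T_t(1_{B(x,2s)}\Lambda_x)\|_b\,dt\le Cs^{2-\frac n{n+1}}\,s^{n-2}D(s)=Cs^{n/b}D(s).$$
This proves (14).

**Step 2.** Let $\varepsilon\le s\le2$. The image of $\{|z|\le s\}$ under $\Phi$ lies within distance $Cs$ of the unit sphere of $V^\perp$, which has dimension $n-\ell$. By Lemma 4.2(b), the set $\{|z|\le s\}$ is covered by $Cs^{\ell-n}$ balls $B(x_i,Cs)$ with $\Phi(x_i)\in V^\perp$.

Since $V\subset\Phi(x_i)^\perp$, we have $|q|\le q_{x_i}$. Also $|q|^2\le C|q|^b$. Decompose $M$ into dyadic shells in $|z|$, and use (14) and Hölder's inequality. This gives
$$\mathcal E(r)\le C\sum_{s=2^ir\le2,\ i\ge0}\big(sL(s)+L(s)^b\big).\tag{15}$$

**Step 3.** Take $V=\Phi(x)^\perp$, so that $\ell=n$. The first two terms in Proposition 4.1 are nonnegative, and $\varrho\le\sqrt2\,r$ on $B(x,r)$. Therefore
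$$r^{2-n}\int_{B(x,r)}\Lambda_x\,d\nu\le C\mathcal E(r).$$

Split the sum of the terms $sL(s)$ in (15) at a scale $s_0$. The part with $s\le s_0$ is at most $C\sqrt{s_0}\,D(r)$. The part with $s>s_0$ is at most $C(n,s_0)\,\varepsilon$. Fixing $s_0$ small enough, we obtain
$$r^{2-n}\int_{B(x,r)}\Lambda_x\,d\nu\le C\varepsilon+\tfrac12D(r)+C|\log\varepsilon|^3D(r)^b.$$
The right side is nonincreasing in $r$, and radii above $1$ contribute at most $C\varepsilon$ to $D$. Taking the supremum gives
$$D(r)\le C_3\varepsilon+C_3|\log\varepsilon|^3D(r)^b\qquad(\varepsilon\le r\le1).$$
Enlarge $C_3$ so that $D(1)\le2C_3\varepsilon$.

Suppose $D(2r)\le2C_3\varepsilon$. Then $D(r)\le2^{n-1}C_3\varepsilon$. Since $b>1$ and $\varepsilon$ is small, the last inequality improves this to $D(r)\le2C_3\varepsilon$. By induction on scales, this bound holds on all of $[\varepsilon,1]$.

Thus $L(s)\le C\varepsilon\log(2+1/s)$ for $s\ge\varepsilon$. Substituting in (15) gives $\mathcal E(r)\le C\varepsilon+C\varepsilon^b|\log\varepsilon|^3\le C\varepsilon$. ∎

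### 4.4. Proof of Theorems 0.5 and 0.4

Let $x,y\in M$ and $\delta=d(\Phi x,\Phi y)$. Choose $V$ of dimension $\ell=n-1$ such that the plane $V^\perp$ contains $\Phi x$ and $\Phi y$. Apply Proposition 4.1 and Lemma 4.4 with $r=\varepsilon$. By Lemma 4.2(c) and Sard's theorem,
$$\int_V\frac{u\,(a-a_0+C\varepsilon)}{\sqrt{1-|\xi|^2}}\,d\xi\le C'\varepsilon,$$
with an integrand that is nonnegative almost everywhere. On $|\xi|\le\varepsilon$ we have $u\ge c\varepsilon^{-\ell}$. Hence there is a regular value $\xi$ with
$$|\xi|\le\varepsilon,\qquad a(\xi)\le2\pi+C\varepsilon.$$

Let $\Gamma\subset z^{-1}(\xi)$ be the closed curve given by Lemma 4.2(c). Along $\Gamma$, the polar angle of the $V^\perp$ component of $F$ varies at speed at most $1+C\varepsilon$. With a suitable orientation, it increases by at least $2\pi$ in one circuit.

Start at a point $x'\in\Gamma$ where this component has direction $\Phi x$. It has direction $\Phi y$ at a point $y'$ where the angle has increased by $\delta$ or by $2\pi-\delta$. In either case, one of the two arcs of $\Gamma$ between $x'$ and $y'$ has length at least $(2\pi-\delta)/(1+C\varepsilon)$. The other arc therefore has length at most $\delta+C\varepsilon$.

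The images $\Phi x'$ and $\Phi y'$ are within $C\varepsilon$ of $\Phi x$ and $\Phi y$. By Lemma 4.2(b), $d(x,x')+d(y,y')\le C\varepsilon$. Together with Lemma 4.2(a), this proves
$$|d(x,y)-d(\Phi x,\Phi y)|\le C\varepsilon.$$
Since $\Phi$ is onto, $d_{GH}(M,\mathbb S^n)\le C\varepsilon_{n+1}$.

Combining this with Theorem 2.1 and Corollary 4.3, we get
$$\operatorname{vol}\mathbb S^n-\operatorname{vol}M\le C\varepsilon_n\le C\varepsilon_{n+1}\le C(\operatorname{vol}\mathbb S^n-\operatorname{vol}M),$$
$$d_{GH}(M,\mathbb S^n)\le C\varepsilon_{n+1}\le C(\pi-\operatorname{rad}M)\le C\,d_{GH}(M,\mathbb S^n).$$
For $k\in\{n,n+1\}$ we also have
$$c\,\varepsilon_k\le\eta_k\le2\gamma_k\le2\,d_{GH}(M,\mathbb S^n).$$
This proves Theorem 0.5.

It also gives the upper bound of Theorem 0.4 for $k\ge n$. The range $2\le k\le n-1$ was treated in Section 3, and the case $k=1$ is (0). The lower bound and the optimality were proved in Section 2. ∎

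## References

[A] E. Aubry, *Pincement sur le spectre et le volume en courbure de Ricci positive*, Ann. Sci. École Norm. Sup. 38 (2005), 387–405.

[B] J. Bertrand, *Pincement spectral en courbure de Ricci positive*, Comment. Math. Helv. 82 (2007), 323–352.

[BBG] P. Bérard, G. Besson, S. Gallot, *Sur une inégalité isopérimétrique qui généralise celle de Paul Lévy–Gromov*, Invent. Math. 80 (1985).

[C1] T. Colding, *Shape of manifolds with positive Ricci curvature*, Invent. Math. 124 (1996).

[C2] T. Colding, *Large manifolds with positive Ricci curvature*, Invent. Math. 124 (1996).

[CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CJN] J. Cheeger, W. Jiang, A. Naber, *Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below*, Ann. of Math. 193 (2021).

[CMS] F. Cavalletti, A. Mondino, D. Semola, *Quantitative Obata's theorem*, Anal. PDE 16 (2023); arXiv:1910.06637.

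[CN] T. Colding, A. Naber, *Sharp Hölder continuity of tangent cones for spaces with a lower Ricci curvature bound and applications*, Ann. of Math. 176 (2012).

[FGS] M. Fathi, I. Gentil, J. Serres, *Stability estimates for the sharp spectral gap bound under a curvature-dimension condition*, Ann. Inst. Fourier 74 (2024).

[H] S. Honda, *Ricci curvature and almost spherical multi-suspension*, Tohoku Math. J. 61 (2009).

[Ko] B. Kotschwar, *Hamilton's gradient estimate for the heat kernel on complete manifolds*, Proc. Amer. Math. Soc. 135 (2007).

[KP] J. Kim, J. Park, *Rigidity and volume pinching for the sharp gradient estimate in positive Ricci curvature*, arXiv:2609.03739.

[KW] V. Kapovitch, B. Wilking, *Structure of fundamental groups of manifolds with Ricci curvature bounded below*, arXiv:1105.5955.

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

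[P] P. Petersen, *On eigenvalue pinching in positive Ricci curvature*, Invent. Math. 138 (1999), 1–21; erratum, 155 (2004).

[WZ] B. Wang, X. Zhao, *Canonical diffeomorphisms of manifolds near spheres*, arXiv:2109.14803.
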